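\documentclass[12pt,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\def\R{\mathbb R}\def\Z{\mathbb Z}\def\T{\mathbb T}
\def\w{\mathcal W}\def\E{\mathcal E}\def\G{\mathcal G}
\def\cO{\mathcal O}\def\cZ{\mathcal Z}\def\cU{\mathcal U}
\def\cN{\mathcal N}\def\cK{\mathcal K}\def\Y{\mathbf Y}
\def\e{\varepsilon}\def\om{\omega}\def\rk{\operatorname{rk}}

\begin{document}
\title{Minimality of strong foliations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $L$ be an irreducible hyperbolic toral automorphism whose stable subspace is split into a strong and a weak part. Suppose that the weak eigenvalues have distinct moduli and that the strong part has the larger dimension. We prove that for every smooth diffeomorphism $C^1$ close to $L$, every strong stable leaf is dense. The weak part may have any dimension, and there is no assumption of genericity, accessibility, or volume preservation. The proof combines normal forms with Lebesgue's covering theorem, which gives infinite paths in strong leaves along which the holonomy is distal.
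\end{abstract}
\maketitle

\section{Introduction}

In this paper we study density of strong stable leaves for perturbations of a hyperbolic automorphism $L$ of $\T^d$. We assume that $L$ is \emph{irreducible}, that is, its characteristic polynomial does not factor over $\mathbb Q$. Then every nonzero $L$-invariant subspace of $\R^d$ has dense image in $\T^d$. So all invariant linear foliations are \emph{minimal}: each of their leaves is dense.

A Lyapunov space of $L$ is the sum of the generalized eigenspaces for all eigenvalues of a given modulus. We fix a dominated splitting of the stable subspace,
$$E^s=E^{ss}\oplus E^{ws},$$
into nonzero sums of Lyapunov spaces, with $E^{ss}$ contracted more strongly. A $C^\infty$ diffeomorphism $f$ that is $C^1$ close to $L$ is Anosov, and $h\circ f=L\circ h$ for a homeomorphism $h$ close to the identity. Its stable bundle splits accordingly as $\E^s=\E^{ss}\oplus\E^{ws}$. These three bundles are tangent to foliations $\w^s$, $\w^{ss}$, and $\w^{ws}$.

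The conjugacy takes $\w^s$ and $\w^{ws}$ to linear foliations, so these two are minimal. For $\w^{ss}$ this argument works only in exceptional cases. Indeed, $h(\w^{ss})$ is linear exactly when $\w^{ss}$ is jointly integrable with the unstable foliation \cite{GSh}, and Kalinin and Sadovskaya showed that the weak component of $h$ is then $C^\infty$ \cite{KS25}. Our main result covers all perturbations.

\begin{theorem}[Minimality of a strong foliation]\label{main}
Let $L$ be an irreducible hyperbolic automorphism of $\,\T^d$ whose Lyapunov spaces in $E^{ws}$ are one-dimensional. Suppose that
$$\dim E^{ss}>\dim E^{ws}.$$
Then $\w^{ss}$ is minimal for every $C^\infty$ diffeomorphism $f$ sufficiently $C^1$ close to $L$.
\end{theorem}

Gogolev raised the problem of robust minimality of invariant foliations near irreducible automorphisms with simple real spectrum in \cite[Section 4]{G08}. It resisted solution even on $\T^3$, see \cite{BDU,GMK}. The criterion of Pujals and Sambarino \cite{PS} does not apply, since it requires some expansion in the central direction. The closest earlier work is by Avila, Crovisier, and Wilkinson \cite{ACW}. For a \emph{one-dimensional} weak bundle they proved that minimality is robust in the absence of joint integrability. They also announced, with Eskin, Potrie, and Zhang, that it always holds on $\T^3$. Their method uses crossings of strong leaves, which have codimension one in the stable leaves. To our knowledge, Theorem \ref{main} is the first result giving minimality on a full neighborhood of an automorphism with $\dim E^{ws}\ge2$.

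We prove a more precise statement. For a periodic point $x$ of $f$, let $\chi(x)$ be the vector of its Lyapunov exponents on $\E^{ws}$, listed in increasing order. Let $\rk(f)$ be the dimension of the affine span of these vectors. Since $\rk(f)\le\dim E^{ws}$, the next theorem contains Theorem \ref{main}.

\begin{theorem}[Minimality and periodic data]\label{rank}
Let $L$ be an irreducible hyperbolic automorphism of $\,\T^d$ whose Lyapunov spaces in $E^{ws}$ are one-dimensional. If a $C^\infty$ diffeomorphism $f$ is sufficiently $C^1$ close to $L$ and $\rk(f)<\dim E^{ss}$, then $\w^{ss}$ is minimal.
\end{theorem}

Applying Theorem \ref{main} to $f$ and $f^{-1}$, we obtain partially hyperbolic systems with center of arbitrarily large dimension and both strong foliations robustly minimal.

\begin{corollary}\label{cor}
Let $L$ be an irreducible hyperbolic automorphism of $\,\T^d$ whose eigenvalues have distinct moduli, and let $f$ be a $C^\infty$ diffeomorphism sufficiently $C^1$ close to $L$. Then every strong stable foliation of $f$ of dimension greater than $\frac12\dim E^s$ is minimal, and so is every strong unstable foliation of dimension greater than $\frac12\dim E^u$.
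\end{corollary}

\begin{remark}[The hypotheses]
We do not settle the problem for all splittings. Non-real weak eigenvalues are not covered. Neither is the case $\rk(f)\ge\dim E^{ss}$, which includes typical perturbations when $\dim E^{ss}=1$. We do not claim that either restriction is necessary. The eigenvalues outside $E^{ws}$ need not be real.
\end{remark}

\noindent{\bf Normal forms and distality.}
We follow two nearby strong leaves and study their relative displacement. This scheme goes back to Margulis \cite{M} and underlies the topological drift of \cite{ACW}. As in \cite{KS25}, we use normal forms to place the holonomies in a Lie group.

The main difficulty is that strong holonomy distorts the weak directions without bound. The closure of a leaf is not known to be $f$-invariant, so the distortion cannot be undone by iterating $f$. Our key observation is that the logarithmic distortion is essentially a continuous map from the leaf to $\R^{\rk(f)}$. By Lebesgue's covering theorem it is nearly constant along arbitrarily long paths. Along these paths the holonomy is distal, which leads to the dichotomy in Theorem \ref{dich}.

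\medskip
\noindent{\bf Structure of the paper.}
Section \ref{ex} contains examples and two lemmas about $L$, and Section \ref{prelim} sets up the normal forms. Theorem \ref{dich} is proved in Section \ref{distal}. We apply it to invariant sets in Section \ref{inv}, and to closures of individual leaves in Section \ref{proof}.

\section{Examples and irreducibility}\label{ex}

\subsection{Examples}
{\bf (i)} The logarithmic embedding of the units of a totally real field of degree $d$ is a lattice in a hyperplane of $\R^d$, so it meets every open cone in that hyperplane. Thus there are units whose conjugates have distinct moduli different from $1$, with any prescribed number from $1$ to $d-1$ of them less than $1$. Multiplication by such a unit on the ring of integers is an automorphism as in Corollary \ref{cor}. So Theorem \ref{main} applies with $\dim E^{ws}=c$ whenever $d\ge2c+2$.

{\bf (ii)} Let $e\in E^{ws}$ be an eigenvector and let $f(x)=Lx+\theta(x)e$, where $\theta$ is smooth and $C^1$ small. Then $Df$ and $L$ induce the same map on $\R^d/\R e$, and hence $\rk(f)\le1$. Theorem \ref{rank} gives minimality as soon as $\dim E^{ss}\ge2$, whatever the dimension of $E^{ws}$.

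\subsection{Irreducibility}
From now on $L$ is as in Theorem \ref{rank}. All its powers are irreducible. Indeed, the eigenvalues of $L^n$ are Galois conjugate and one of them is simple.

\begin{lemma}\label{tori}
If $\,\mathbb S\subset\T^d$ is a subtorus of positive dimension, then for every $\eta>0$ some $L^n\mathbb S$, $n\ge0$, is $\eta$-dense.
\end{lemma}

\begin{proof}
There is a finite set of nontrivial characters such that every subtorus that is not $\eta$-dense is annihilated by one of them. Otherwise the Haar measures of some such subtori would converge to that of $\T^d$. If the lemma fails, van der Waerden's theorem gives $n\ge0$, $m\ge1$, and one character annihilating $L^{n+lm}\mathbb S$ for $0\le l<d$. By the Cayley--Hamilton theorem, the tangent spaces of these subtori span an $L^m$-invariant subspace. It is rational, nonzero, and proper, which is impossible.
\end{proof}

\begin{lemma}\label{ray}
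Let $A\subset E^s$ and $C>0$. Suppose that for every $J$ there is $v\in E^s$ with $|v|\ge J$ such that $0,v,\dots,Jv$ lie within distance $C$ of $A$. Then there are $n_l\to\infty$ and a unit vector $e\in E^s$ such that every point of the ray $\R_+e$ is a limit of points $u_l\in L^{n_l}A$.
\end{lemma}

\begin{proof}
For each $J$ take the first $n$ with $|L^nv|\le J^{-1/2}$. As $J\to\infty$ we have $n\to\infty$, $|L^nv|\to0$, and $J|L^nv|\to\infty$. Let $e$ be a limit direction of the vectors $L^nv$.
\end{proof}

\section{Preliminaries on foliations and normal forms}\label{prelim}

\subsection{Invariant foliations}
Let $k=\dim E^{ss}$ and $c=\dim E^{ws}$. We write $E^0=E^{ss}$ and $E^{ws}=E^1\oplus\dots\oplus E^c$, where the lines $E^i$ have exponents $\chi_1<\dots<\chi_c<0$. Let $\chi_0$ be the largest exponent on $E^0$. Passing to $L^2$ and $f^2$, we assume that the eigenvalues on $E^{ws}$ are positive. The symbols $E^{\le p}$ and $E^{>p}$ denote the corresponding sums in $E^s$.

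We fix $\e>0$ less than a quarter of each gap in $\chi_0<\dots<\chi_c<0$. For $f$ close to $L$ there is a H\"older invariant splitting $\E^s=\E^0\oplus\dots\oplus\E^c$. For $i\ge1$ the line $\E^i$ is spanned by a continuous unit vector field $e_i$, and $Df$ multiplies $e_i$ by a factor in $[e^{\chi_i-\e},e^{\chi_i+\e}]$.

For $v\in\R^d$ we use the notation
$$x+v:=h^{-1}(h(x)+v),\qquad\text{so that}\qquad f(x+v)=fx+Lv.$$
These translations are isometries for the distance pulled back by $h$. Tangent spaces always refer to the smooth structure of $f$.

We have $\w^s(x)=x+E^s$, and $v\mapsto x+v$ is injective on $E^s$. The bundle $\E^{\le p}$ is uniquely integrable to a strong foliation $\w^{\le p}$. The bundle $\E^{>p}$ is tangent to a foliation with uniformly $C^1$ leaves
$$\w^{>p}(x)=x+E^{>p},$$
see \cite{G08,GKS}. Any $C^1$ curve tangent to $\E^{>p}$ lies in one such leaf. Indeed, if its endpoints differ by $v\in E^s$, then $|L^{-n}v|=O(e^{n(\e-\chi_{p+1})})$, and so $v\in E^{>p}$.

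Two leaves of $\w^{\le p}$ and $\w^{>p}$ in the same stable leaf meet exactly once. This holds locally by transversality, and globally since $f$ contracts stable leaves. Therefore
\begin{equation}\label{graph}
\w^{\le p}(x)=\{x+t+\gamma^p_x(t):\,t\in E^{\le p}\},\qquad\gamma^p_x(t)\in E^{>p}.
\end{equation}
Here $\gamma^p_x(t)$ is continuous in $(x,t)$, vanishes at $t=0$, and satisfies
$$\gamma^p_{fx}(Lt)=L\gamma^p_x(t),\qquad
\gamma^p_x(t+t')=\gamma^p_x(t)+\gamma^p_{x+t+\gamma^p_x(t)}(t').$$
Restricting $t$ in \eqref{graph} to $E^p$, $p\ge1$, gives the leaves of a foliation $\w^p$ tangent to $\E^p$.

\subsection{Normal forms}
Consider a polynomial map $\E^s_x\to\E^s_y$ that fixes $0$ and has invertible linear part. We assign to each variable the exponent of the corresponding Lyapunov space of $L$. The map is \emph{sub-resonance} if, in each monomial of a component with exponent $\chi$, the exponents of the variables add up to at least $\chi$. The following result builds on \cite{GK}.

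\begin{theorem}[{\cite{KS16}, \cite[Theorem 4.6]{K24}}]\label{NF}
If $f$ is sufficiently $C^1$ close to $L$, there are $C^\infty$ diffeomorphisms $\varphi_x:\w^s(x)\to\E^s_x$ with $\varphi_x(x)=0$ and $D_x\varphi_x=\mathrm{Id}$, continuous in $x$ in the $C^1$ topology on compact sets, such that
\begin{itemize}
\item[(1)] $\varphi_{fx}\circ f\circ\varphi_x^{-1}$ is a sub-resonance polynomial;
\item[(2)] for $y\in\w^s(x)$, the map $\varphi_y\circ\varphi_x^{-1}$ is a composition of a sub-resonance polynomial with a translation.
\end{itemize}
\end{theorem}

Let $q_x=(q_x^1,\dots,q_x^c):\w^s(x)\to\R^c$ consist of the components of $\varphi_x$ along $e_1(x),\dots,e_c(x)$. Put $q_x^{>p}=(q_x^{p+1},\dots,q_x^c)$. The maps in (2) permute the affine subspaces parallel to $\E^{\le p}$. So the level sets of $q_x^{>p}$ are tangent to $\E^{\le p}$, and they are the leaves of $\w^{\le p}$. In particular, $q_x^{>p}$ is a $C^1$ diffeomorphism of $\w^{>p}(x)$ onto $\R^{c-p}$. We obtain well defined maps of $\R^c$,
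$$T(x,v)=q_{x+v}\circ q_x^{-1}\quad(v\in E^s),\qquad F_x=q_{fx}\circ f\circ q_x^{-1}.$$
They depend continuously on the parameters and have the triangular form
\begin{equation}\label{tri}
q_i\mapsto\alpha_iq_i+P_i(q_{i+1},\dots,q_c),\qquad\alpha_i>0,
\end{equation}
with polynomials $P_i$ of degree at most some $D_0$. The map $F_x$ fixes $0$ and has diagonal linear part. Also, $T$ is a cocycle over the translation action of $E^s$ on $\T^d$.

For $D\ge D_0$, give $q_i$ the weight $D^{c-i}$. The maps \eqref{tri} in which each $P_i$ has weighted degree at most $D^{c-i}$ form a group $G$. It acts faithfully on the polynomials of weighted degree at most $D^{c-1}$, and it is the identity component of a real algebraic group. The homomorphism
$$a:G\to\R^c,\qquad a(g)=(\log\alpha_1,\dots,\log\alpha_c),$$
has unipotent kernel $G_1$.

The map $P^n_x=q_{f^{-n}x}\circ f^{-n}\circ q_x^{-1}$ is a product of $n$ elements of a compact subset of $G$, and its inverse represents $f^n$. Hence there are $\beta,\kappa>0$, independent of $D$, such that
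\begin{equation}\label{est}
\mathrm{Lip}\big(P_x^n|_{\{|q|\le1\}}\big)\le e^{\beta n},\qquad
|(P_x^n)^{-1}q|\le C_se^{-\kappa n}\ \text{ for }|q|\le s.
\end{equation}
We fix $D\ge D_0$ with $D\kappa>2\beta$.

\subsection{Triangular graphs}
For $I\subset\{1,\dots,c\}$, let $\cO_I$ be the $G$-orbit of the coordinate subspace $\R^I\subset\R^c$. Its elements are the graphs
$$Y=\{q:\ q_j=R_j(q_i:\,i\in I,\ i>j)\ \text{ for all }j\notin I\},$$
where $R_j$ is a polynomial of weighted degree at most $D^{c-j}$. We identify $\cO_I$ with the vector space of coefficients of the $R_j$ and fix a norm on it. The group $G$ acts algebraically on each power $\cO_I^r$, so the following standard facts apply.
\begin{itemize}
\item[(A1)] The orbits of the unipotent group $G_1$ are closed. This is the Kostant--Rosenlicht theorem \cite[4.10]{B}, with \cite[2.3]{BH} for real points.
\item[(A2)] Each $G$-orbit is open in its closure and is homeomorphic to $G/H$. The stabilizer $H$ has finitely many components. See \cite[Chapters 2, 3]{Z}.
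\end{itemize}

\section{Distality along strong leaves}\label{distal}

For the rest of the paper we assume that $\rk(f)<k$. Let $\cO=\cO_I$, and let $E'\subset E^s$ be a subspace such that $\w^{ss}(x)\subset x+E'$ for all $x$. It acts on $\T^d\times\cO^r$ by
$$(x,\Y)+v=(x+v,\ T(x,v)\Y).$$
Let $\cZ\subset\T^d\times\cO$ be closed and $E'$-invariant, with fibers $\cZ_x\subset\cO$. We say that $\cZ$ \emph{has progressions} if there are $z\in\cZ$ and a bounded set $\mathcal C\subset\cO$ with the following property: for every $J$ there is $v\in E'$ with $|v|\ge J$ and
$$z+lv\in\T^d\times\mathcal C\qquad\text{for }l=0,\dots,J.$$

\begin{theorem}[Progressions or continua]\label{dich}
Suppose that for some $(x_*,Y_*)\in\cZ$ the set
\begin{equation}\label{bdd}
\{T(x_*,v)Y_*:\ v\in E',\ x_*+v\in\w^{ss}(x_*)\}
\end{equation}
is bounded. If $\cZ$ does not have progressions, then
\begin{itemize}
\item[(a)] some fiber $\cZ_x$ has an unbounded connected component, and
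\item[(b)] some fiber $\cZ_x$ contains a nonconstant smooth curve.
\end{itemize}
\end{theorem}

\subsection{Tracks}
Let $\cZ^r$ be the set of $(x,\Y)$ with $\Y\in(\cZ_x)^r$. A \emph{track} in $\cZ^r$ consists of a minimal homeomorphism $S$ of a compact metric space $\Omega$ and continuous maps $z=(x,\Y):\Omega\to\cZ^r$ and $w:\Omega\to E'$, subject to the following conditions. Let $p_n(\om)$, $n\in\Z$, be the additive cocycle over $S$ generated by $w$, and let $T_n(\om)=T(x(\om),p_n(\om))$. We require that
\begin{itemize}
\item $z(S\om)=z(\om)+w(\om)$;
\item $|p_n(\om)|\to\infty$ as $n\to\infty$, for each $\om$;
\item $a(T_n(\om))$ is bounded uniformly in $n$ and $\om$.
\end{itemize}
The next lemma is the only place where the inequality $\rk(f)<k$ is used directly.

\begin{lemma}\label{track}
If the set \eqref{bdd} is bounded, then there is a track in $\cZ$ with zero-dimensional $\Omega$.
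\end{lemma}

\begin{proof}
The function $\psi(x)=a(F_x)$ is H\"older, and its averages over periodic orbits are the vectors $\chi(x)$. Iterating the relation $F_{x+v}T(x,v)=T(fx,Lv)F_x$ gives
$$a(T(x,v))=\sum_{n\ge0}\big(\psi(f^nx)-\psi(f^n(x+v))\big).$$
If a linear functional $\xi$ is constant on the vectors $\chi(x)$, then $\xi\circ\psi$ is cohomologous to a constant by the Liv\v{s}ic theorem, and so $\xi(a(T))$ is bounded. Thus $a(T)$ stays within bounded distance of its orthogonal projection to a subspace $\Pi$ of dimension $\rk(f)$.

Identify $E^0$ with $\R^k$ and put $v(t)=t+\gamma^0_{x_*}(t)\in E'$. Let $b(t)\in\Pi$ be the projection of $a(T(x_*,v(t)))$. By the cocycle identities, $v(t')-v(t)$ and $b(t')-b(t)$ are uniformly bounded for $|t'-t|\le\sqrt k$.

Cover $\Pi$ by open sets of diameter at most $1$ with multiplicity at most $\rk(f)+1\le k$. The components of their preimages under $b$ in a cube $[0,s]^k$ form an open cover of the cube with multiplicity at most $k$. Lebesgue's covering theorem \cite[Chapter IV]{HW} says that such a cover has a member meeting two opposite faces. So there is a path of diameter at least $s$ along which $b$ varies by at most $1$. We approximate it by a lattice path and erase loops. This gives arbitrarily long injective nearest-neighbor paths $(t_n)$ in $\Z^k$ along which $a(T(x_*,v(t_n)))$ varies by at most a fixed constant.

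To each such path attach the sequence
$$z_n=(x_*,Y_*)+v(t_n),\qquad w_n=v(t_{n+1})-v(t_n).$$
These take values in fixed compact sets. The two-sided sequences that are limits of shifts of these finite sequences form a nonempty compact shift-invariant set. Any minimal subset $\Omega$ is a track. Here $|p_n|\to\infty$ because the $E^0$-components of $p_n$ form an injective lattice path.

Finally, take a continuous surjection $\pi$ from the Cantor set onto $\Omega$. Replace $\Omega$ by a minimal set of the shift on the sequences $(b_n)$ with $\pi b_{n+1}=S\pi b_n$. This set is zero-dimensional.
\end{proof}

Given a track in $\cZ^r$, define $\hat S(\om,\Y)=(S\om,T_1(\om)\Y)$ on $\Omega\times\cO^r$.

\begin{lemma}\label{rec}
A point with bounded backward $\hat S$-orbit lies in a compact minimal set of $\hat S$.
\end{lemma}

\begin{proof}
First we check distality. Suppose that $a(g_n)$ is bounded and that $g_n\Y$ and $g_n\Y'$ have a common limit. Write $g_n=d_nu_n$ with $d_n$ diagonal and $u_n\in G_1$. Along a subsequence $d_n$ converges, so $u_n(\Y,\Y')$ converges to a point of the diagonal in $\cO^r\times\cO^r$. By (A1) this point lies in the orbit of $(\Y,\Y')$, and hence $\Y=\Y'$.

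The rest is the Auslander--Ellis argument \cite{A}. Let $\beta\mathbb N$ act by negative iterates on $\Omega$ and on the closure of the backward orbit of the given point $(\om,\Y)$. Since $S$ is minimal, the elements of a minimal left ideal that fix $\om$ form a nonempty closed subsemigroup. It contains an idempotent $u$. The point $u(\om,\Y)=(\om,\Y')$ lies in a minimal set, and $u(\om,\Y')=u(\om,\Y)$. So $T_{-n}(\om)\Y$ and $T_{-n}(\om)\Y'$ have a common limit along a subsequence. Thus $\Y=\Y'$.
\end{proof}

Now fix $\om_0\in\Omega$, and write $x_0=x(\om_0)$ and $p_n=p_n(\om_0)$. We move nearby points by the same vectors $p_n$.

\begin{lemma}[First exit]\label{exit}
Let $\cU\subset\Omega\times\cO^r$ be open and bounded. Let $(x_l,\Y_l)$ be points with $x_l\to x_0$. Suppose that $n_l$ is the first $n\ge0$ with
$$(S^n\om_0,\ T(x_l,p_n)\Y_l)\notin\cU,$$
and that $n_l\to\infty$. Then there is a point $(\om,\Y)\notin\cU$ which lies in a minimal set $\hat\Omega\subset\overline{\cU}$ of $\hat S$, and such that $(x(\om),\Y)$ is a limit point of $(x_l,\Y_l)+p_{n_l}$.
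\end{lemma}

\begin{proof}
The exit points are bounded, since each is obtained from a point of $\cU$ by one bounded step. Let $(\om,\Y)\notin\cU$ be a limit point. The distance from $x_l+p_n$ to $x(S^n\om_0)=x_0+p_n$ does not depend on $n$ and tends to $0$. By continuity of $T$, for each $m\ge1$ the points at time $n_l-m$ converge to $\hat S^{-m}(\om,\Y)$ along the same subsequence. So this point lies in $\overline{\cU}$. By Lemma \ref{rec}, the closure of $\{\hat S^{-m}(\om,\Y):m\ge1\}$ is a minimal set containing $(\om,\Y)$.
\end{proof}

\subsection{Proof of Theorem \ref{dich}}
Let $\cZ'\subset\cZ^r$ be $E'$-invariant, and let $\cK\subset\cZ'$ be compact and nonempty. We call $\cK$ \emph{stable} in $\cZ'$ if for each neighborhood $\cN$ of $\cK$ in $\cZ'$ there are neighborhoods $\cN'\subset\cN$ of $\cK$ and $\Omega'$ of $\om_0$ such that
$$\cN'+p_n\subset\cN\qquad\text{whenever }n\ge0\text{ and }S^n\om_0\in\Omega'.$$

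If there is a stable set, then $\cZ$ has progressions. To see this, start with a bounded $\cN_0$ and put $\cN_{l+1}=\cN_l'$ for $l<J$. Choose $n$ such that $|p_n|\ge J$ and $S^n\om_0$ lies in all $J$ of the corresponding sets $\Omega'$. For $z\in\cK$ we get $z+lp_n\in\cN_{J-l}\subset\cN_0$ for $l\le J$, and we project to $\cZ$. So it suffices to find a stable set when (a) fails and when (b) fails.

\medskip
\noindent{\bf Suppose that (a) fails.}
We adapt a classical argument for zero-dimensional flows, compare \cite{AGW}. Take the track of Lemma \ref{track}, and let $C_\om$ be the component of $\Y(\om)$ in $\cZ_{x(\om)}$. It is compact, and $T_n(\om)C_\om=C_{S^n\om}$.

A compact component of a closed subset of $\cO$ has arbitrarily small open neighborhoods whose boundaries miss that subset. If $U$ is such a neighborhood of $C_\om$, then for $\om'$ near $\om$ we still have $\Y(\om')\in U$ and $\partial U\cap\cZ_{x(\om')}=\emptyset$, and hence $C_{\om'}\subset U$. Since $\Omega$ is zero-dimensional, there is a locally constant family of bounded open sets $U_\om$ with
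$$C_\om\subset U_\om,\qquad\partial U_\om\cap\cZ_{x(\om)}=\emptyset,$$
and with $U_{\om_0}$ inside any prescribed neighborhood of $C_{\om_0}$.

Let $\cK=\{x_0\}\times C_{\om_0}$. We claim that every $(x',Y')\in\cZ$ close enough to $\cK$ satisfies $T(x',p_n)Y'\in U_{S^n\om_0}$ for all $n\ge0$. Otherwise there are points approaching $\cK$ that exit $\cU=\{(\om,Y):Y\in U_\om\}$. Their first exit times tend to infinity, since $C_{S^n\om_0}\subset U_{S^n\om_0}$ for each $n$. Lemma \ref{exit} then gives a point of $\partial U_\om\cap\cZ_{x(\om)}$, a contradiction.

For $S^n\om_0$ near $\om_0$ we have $U_{S^n\om_0}=U_{\om_0}$, and $x'+p_n$ is near $x'$. So the claim shows that $\cK$ is stable in $\cZ$.

\medskip
\noindent{\bf Suppose that (b) fails.}
Among all $r$, all tracks in $\cZ^r$, and all $\om_0$, make a choice for which the stabilizer $H\subset G$ of $\Y_0=\Y(\om_0)$ has the least dimension, and then the least number of components. By minimality of $S$, the orbits $G\Y(\om)$ all have the same closure. By (A2) they all equal $G\Y_0$. Put
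$$B=\{Y\in\cZ_{x_0}:\ HY=Y\},\qquad\Sigma=\{g\in\mathrm{Norm}(H):\ gB\subset B\}.$$
Then $\Y_0\in B^r$, and $\Sigma/H$ is a closed subsemigroup of the Lie group $\mathrm{Norm}(H)/H$.

The identity is isolated in $\Sigma/H$. Otherwise we could take $\exp X_l\in\Sigma/H$ with $X_l\to0$ and $X_l/|X_l|\to X$. Limits of powers would give $\exp(\tau X)\in\Sigma/H$ for all $\tau\ge0$. Then $\exp(\tau X)\Y_0$ would be a nonconstant smooth curve in $B^r$, and (b) would hold.

Using (A2), we see that every sufficiently small $\eta>0$ has two properties:
\begin{itemize}
\item if $g\in\Sigma$ and $|g\Y_0-\Y_0|\le\eta$, then $g\in H$;
\item the points of $\overline{G\Y_0}$ within distance $\eta$ of $\Y(\Omega)$ lie in $G\Y_0$.
\end{itemize}
Consider the set
$$\cZ'=\{(x,g\Y_0):\ g\in G,\ gB\subset\cZ_x\}\subset\cZ^r.$$
It is $E'$-invariant, contains $z(\om_0)$, and is relatively closed in $\T^d\times G\Y_0$. We claim that every $(x',\Y')\in\cZ'$ close enough to $z(\om_0)$ satisfies
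$$|T(x',p_n)\Y'-\Y(S^n\om_0)|<\eta\qquad\text{for all }n\ge0.$$
As $\eta$ is arbitrarily small, this will show that $\{z(\om_0)\}$ is stable in $\cZ'$.

If the claim fails, we apply Lemma \ref{exit} to $\cU=\{(\om,\Y'):|\Y'-\Y(\om)|<\eta\}$. The resulting minimal set $\hat\Omega\subset\overline{\cU}$ differs from the graph of $\om\mapsto\Y(\om)$, so it is disjoint from it. For $(\om,\Y')\in\hat\Omega$ the point $(x(\om),\Y')$ lies in the closure of $\cZ'$, and hence in $\cZ'$ by the choice of $\eta$. Since $\hat\Omega$ projects onto $\Omega$, it contains a point $(\om_0,g\Y_0)$ with
$$g\notin H,\qquad gB\subset\cZ_{x_0},\qquad|g\Y_0-\Y_0|\le\eta.$$

The map $(\om,\Y')\mapsto(x(\om),\Y(\om),\Y')$ makes $\hat\Omega$ a track in $\cZ^{2r}$. The stabilizer of $(\Y_0,g\Y_0)$ is $H\cap gHg^{-1}$, so by our choice it equals $H$. The groups $H\subset gHg^{-1}$ have the same dimension and number of components, and therefore $g$ normalizes $H$. Then $gB$ consists of $H$-fixed points of $\cZ_{x_0}$, so $g\in\Sigma$. This contradicts the choice of $\eta$ and completes the proof. \qed

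\section{Invariant saturated sets}\label{inv}

We call a set \emph{saturated} if it is a union of leaves of $\w^{ss}$. The following step will be used to show that the strong holonomy is nondegenerate at every point.

\begin{proposition}\label{dyn}
A nonempty closed saturated set $\Lambda$ with $f\Lambda=\Lambda$ equals $\T^d$.
\end{proposition}

Put $\Lambda_x=q_x(\Lambda\cap\w^s(x))$. The set $\{(x,q):q\in\Lambda_x\}$ is closed, and
$$\Lambda\cap\w^s(x)=q_x^{-1}\Lambda_x,\qquad T(x,v)\Lambda_x=\Lambda_{x+v},\qquad F_x\Lambda_x=\Lambda_{fx}.$$
Let $m$ be the largest dimension of a $C^\infty$ submanifold of $\R^c$ contained in some $\Lambda_x$.

\begin{lemma}\label{blow}
There are $I$ with $|I|=m$, a point $y$, and $Y\in\cO_I$ such that $Y\subset\Lambda_y$ and the set $\{T(y,v)Y:\ y+v\in\w^{ss}(y)\}$ is bounded.
\end{lemma}

\begin{proof}
For $m=0$ take any $y\in\Lambda$ and $Y=\{0\}$. Let $m>0$, and write $\R^{\le i}$ for the span of the first $i$ coordinate vectors. Every $m$-dimensional submanifold $Y_0\subset\Lambda_x$ has an open piece on which the numbers $d_i=\dim(TY_0\cap\R^{\le i})$ are constant. Among all $x$ and all such pieces, choose $Y_0$ with the largest $\sum d_i$.

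\smallskip
\emph{Step 1: a limit graph.}
The manifold $M=q_x^{-1}Y_0$ has an open subset on which the dimensions of all $TM\cap\E^{>i}$ are constant. Changing the base point in the stable leaf, which does not affect the $d_i$, we assume that $x$ lies in this subset. Let $M'$ be a relatively compact neighborhood of $x$ in it. Let $I$ be the set of $i\ge1$ for which $TM'\cap\E^{>i-1}\ne TM'\cap\E^{>i}$. Then $|I|=m$, and $TM'$ is spanned by $\E^0$ and by bounded vector fields in $e_i+\E^{>i}$, $i\in I$. By domination, the tangent spaces of $f^{-n}M'$ approach $\E^0\oplus\bigoplus_{i\in I}\E^i$ uniformly. Also, the intrinsic distance from $x_n=f^{-n}x$ to the boundary of $f^{-n}M'$ tends to infinity.

Write $P_n=P^n_x$. We intersect $f^{-n}M'$ with $\w^{ws}(x_n)$ and apply the chart $q_{x_n}$. For large $n$ we find that $P_nY_0$ contains the graph of a $1$-Lipschitz map $R_n$ with $R_n(0)=0$, defined on the ball $B_\rho\subset\R^I$. Here $\rho>0$ depends only on $f$. Along a subsequence, $x_n\to y$ and $R_n\to R$ uniformly. The convergence is $C^1$, and the graph of $R$ is tangent to the image of $\bigoplus_{i\in I}\E^i$ under the chart $q_y|_{\w^{ws}(y)}$.

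Thus the graph of $R$ lies in $\Lambda_y$, and its tangent spaces meet $\R^{\le i}$ in dimension $|I\cap[1,i]|$. For the graph of $R_n$ this dimension is $d_i$, since $P_n$ is triangular. Hence
\begin{equation}\label{di}
d_i\le|I\cap[1,i]|.
\end{equation}

\emph{Step 2: equality in \eqref{di}.}
Let $\sigma$ be a smooth parametrization of $Y_0$ near $0$ with $\sigma(0)=0$, and let $\sigma_D$ be its Taylor polynomial of degree $D$. By \eqref{est} and the choice of $D$,
\begin{equation}\label{taylor}
\sup\{|P_n\sigma(u)-P_n\sigma_D(u)|:\ |u|\le e^{-\kappa n/2}\}\to0.
\end{equation}
By \eqref{est} again, the points of the graph of $R_n$ have the form $P_n\sigma(u)$ with $u=O(e^{-\kappa n})$.

Fix $j\notin I$. The components of $P_n\sigma_D$ with indices in $I\cup\{j\}$ are $m+1$ polynomials of bounded degree in $m$ variables. So they satisfy a nontrivial polynomial relation of bounded degree. Normalizing and passing to a limit, we get a nonzero polynomial $Q$ with $Q(s,R_j(s))=0$ on $B_\rho$. On any open subset of $B_\rho$, consider the first derivative $\partial_{q_j}^lQ$ that does not vanish identically on the graph. The implicit function theorem for $\partial_{q_j}^{l-1}Q$ shows that $R_j$ is smooth on a smaller open subset.

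Doing this for each $j$ in turn, we find an open set where $R$ is smooth. By maximality of $\sum d_i$, equality holds in \eqref{di} for all $i$.

\smallskip
\emph{Step 3: the limit is a triangular graph.}
The projection of $Y_0$ to the coordinates $q_i,\dots,q_c$ has constant rank $m-d_{i-1}=|I\cap[i,c]|$. Hence near $0$ the manifold $Y_0$ is a graph over $\R^I$ in which $q_j$, $j\notin I$, depends only on the $q_i$ with $i\in I$, $i>j$. We take $\sigma$ to be this graph parametrization. Then $Y_D=\sigma_D(\R^I)$ belongs to $\cO_I$, and so does $P_nY_D$.

Write $(s,R_n(s))=P_n\sigma(u_n(s))$. By \eqref{taylor}, the continuous maps $s\mapsto P_n\sigma_D(u_n(s))\in P_nY_D$ converge uniformly to $s\mapsto(s,R(s))$. By Brouwer's theorem their $\R^I$-components eventually cover $B_{\rho/2}$. So the polynomials defining $P_nY_D$ converge to $R$ uniformly on $B_{\rho/2}$. Thus $P_nY_D$ converges to some $Y\in\cO_I$ whose defining polynomial map is bounded by $\rho$ on $B_{\rho/2}$.

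Each point of $Y$ is a limit of points $P_n\sigma_D(u_n)$, where $u_n=O(e^{-\kappa n})$ by \eqref{est}. By \eqref{taylor} it is also the limit of $P_n\sigma(u_n)\in\Lambda_{x_n}$. Hence $Y\subset\Lambda_y$.

Finally, let $y+v\in\w^{ss}(y)$, and choose $v_n\to v$ with $x_n+v_n\in\w^{ss}(x_n)$. For large $n$ these points lie in $f^{-n}M'$, far from its boundary. We repeat the argument with $x_n+v_n$ and $T(x_n,v_n)P_n$ in place of $x_n$ and $P_n$. It shows that the map defining $T(y,v)Y$ is also bounded by $\rho$ on $B_{\rho/2}$. This bound defines a bounded subset of $\cO_I$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{dyn}]
By Lemma \ref{blow}, Theorem \ref{dich} applies to $E'=E^s$ and
$$\cZ=\{(x,Y)\in\T^d\times\cO_I:\ Y\subset\Lambda_x\}.$$
Suppose that $\cZ_x$ contains a nonconstant smooth curve of graphs of maps $R_\tau$. Then $(\tau,s)\mapsto(s,R_\tau(s))\in\Lambda_x$ is an immersion near some point, contrary to the definition of $m$. So (b) fails, and $\cZ$ has progressions, say at $z=(x,Y)$.

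Each graph in a bounded subset of $\cO_I$ has a point of bounded norm. So the points $lv$ of the progressions lie within a fixed distance of $A=\{u\in E^s:x+u\in\Lambda\}$. Since $f^nx+L^nA\subset\Lambda$, Lemma \ref{ray} shows that $\Lambda$ contains a ray $x'+\R_+e$. The closure of this ray is a translate of a subtorus of positive dimension. By Lemma \ref{tori}, $\Lambda=\T^d$.
\end{proof}

\section{Proof of Theorem \ref{rank}}\label{proof}

We add the weak directions one at a time, starting with the fastest. For $0\le p\le c$, let $E$ be a sum of some of the spaces $E^i$ with $E^0\subset E\subset E^{\le p}$. The formula
$$\phi_t(x)=x+t+\gamma^p_x(t),\qquad t\in E,$$
defines a continuous action of $E$ with $f\phi_t=\phi_{Lt}f$. Its orbits are
$$\G^p_E(x)=\w^{\le p}(x)\cap(x+E+E^{>p}).$$
We call $(p,E)$ \emph{admissible} if $\w^{ss}(x)\subset\G^p_E(x)$ for all $x$.

In the next three lemmas $(p,E)$ is admissible, $p<c$, and $j=p+1$. Let $\Phi_x:E\to E^j$ be the $E^j$-component of $\gamma^p_x|_E$.

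\begin{lemma}\label{cont}
If $K\ne\T^d$ is nonempty, closed, and $\phi$-invariant, then $K\cap\w^{>p}(x)$ has an unbounded component in the leaf $\w^{>p}(x)$ for some $x$.
\end{lemma}

\begin{proof}
We identify $\cO_{\{1,\dots,p\}}$ with $\R^{c-p}$. Let $E'=E\oplus E^{>p}$ and
$$\cZ=\{(x,q_x^{>p}(y)):\ y\in K\cap\w^{>p}(x)\}.$$
This set is closed. It is $E'$-invariant, since for $v\in E'$ the orbit $\G^p_E(y)$ meets $\w^{>p}(x+v)$, and $q^{>p}_{x+v}$ is constant on this orbit. For $x_*\in K$ and $Y_*=0$, the set \eqref{bdd} is $\{0\}$. By Theorem \ref{dich}(a), it suffices to rule out progressions.

Suppose that there are progressions at $(x,q_x^{>p}(y))$. Then the graph $A$ of $\gamma^p_y|_E$ satisfies the hypothesis of Lemma \ref{ray}, and $L^nA$ is the graph of $\gamma^p_{f^ny}|_E$. Hence the closed set
$$\mathcal L=\{(x,e):\ |e|=1,\ \text{the graph of }\gamma^p_x|_E\text{ contains }\R_+e\}$$
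is nonempty. With $(x,e)$ it contains $(x+\tau e,e)$ for $\tau\ge0$, and also $(fx,Le/|Le|)$. By Lemma \ref{tori} it contains $\T^d\times\{e'\}$ for some $e'$.

The vectors $u\in E^s$ such that $x+\R u\subset\G^p_E(x)$ for all $x$ form an $L$-invariant subspace. It contains $e'$, so it is dense in $\T^d$. Then all $\phi$-orbits are dense and $K=\T^d$, a contradiction.
\end{proof}

The map $\phi_t:\w^{>p}(x)\to\w^{>p}(\phi_tx)$ is a holonomy of $\w^{\le p}$, so it is a polynomial in the coordinates $q^{>p}$. Its derivative $A_t(x):\E^{>p}_x\to\E^{>p}_{\phi_tx}$ is continuous in $(x,t)$. For $y\in\w^{>j}(x)$ we have
\begin{equation}\label{same}
\Phi_y(t)=\Phi_x(t)\iff\phi_ty\in\w^{>j}(\phi_tx).
\end{equation}

\begin{lemma}\label{nondeg}
If $\Phi\not\equiv0$, then for every $x$ and every nonzero $\xi\in\E^{>p}_x$ there is $t\in E$ with $A_t(x)\xi\notin\E^{>j}$.
\end{lemma}

\begin{proof}
Let $V_x\subset\E^{>j}_x$ consist of the vectors $\xi$ with $A_t(x)\xi\in\E^{>j}$ for all $t\in E$. These subspaces are permuted by $Df$ and by $A_t$, and their union is closed. So the set where $\dim V_x$ is maximal is closed, invariant, and saturated. By Proposition \ref{dyn} it is $\T^d$, and hence $V$ is a continuous invariant subbundle. At a periodic point it is a sum of some of the lines $\E^i$. Since periodic points are dense and $\T^d$ is connected, it is the same sum everywhere.

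Suppose that $V\ne0$, and let $i>j$ be the largest index with $\E^i\subset V$. The curve $\phi_t\w^i(x)$ is tangent to $\E^{>j}$, so it lies in a leaf of $\w^{>j}$. By \eqref{same}, the map $x\mapsto\Phi_x$ is constant on the leaves of $\w^i$.

This map is injective on each leaf of $\w^{>i}$. Indeed, let $y\in\w^{>i}(x)$, $y\ne x$, and $\Phi_y=\Phi_x$. Then $\Phi_{f^ny}=\Phi_{f^nx}$, and these points approach each other inside their leaf. By \eqref{same}, a limit direction from $f^nx$ to $f^ny$ is a unit vector in $V\cap\E^{>i}=0$, which is impossible.

Next we show that $\w^i$ is linear. For $u\in E^i$ put $\Delta(u)=\gamma^i_{x'}(u)-\gamma^i_x(u)\in E^{>i}$. We claim that $|\Delta(u)|<1$ for all $u$ if $x$ and $x'$ are close enough. Otherwise, since $\Delta(0)=0$, there are arbitrarily close $x,x'$ and some $u$ with $|\Delta(u)|=1$. The points $x+u+\gamma^i_x(u)$ and $x'+u+\gamma^i_{x'}(u)$ have the same $\Phi$ as $x$ and $x'$, respectively. In the limit we get $\Phi_y=\Phi_{y+\Delta}$ with $\Delta\in E^{>i}$ and $|\Delta|=1$, contrary to injectivity.

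By chaining, $|\gamma^i_{x'}(u)-\gamma^i_x(u)|$ is bounded over all $x$, $x'$, and $u\in E^i$. The set of these differences is invariant under $L^{-1}$, so they all vanish. Thus $\gamma^i_x|_{E^i}$ does not depend on $x$. By the identities following \eqref{graph}, it is a linear map $E^i\to E^{>i}$ commuting with $L$, and hence it is zero.

So $\w^i(x)=x+E^i$ is dense, and $\Phi_x$ does not depend on $x$. For the same reason as above, $\Phi$ is then a linear map $E\to E^j$ commuting with $L$. Hence $\Phi\equiv0$, a contradiction.
\end{proof}

\begin{lemma}\label{shear}
If $\Phi\not\equiv0$, then every nonempty closed $\phi$-invariant set $K$ contains a leaf of $\w^j$.
\end{lemma}

\begin{proof}
We may assume that $K\ne\T^d$. The leaves of $\w^j$ are orbits of a continuous flow, so it suffices to find a half-leaf in $K$ and take its limit set. On $\w^{>p}(x)$ we use the coordinates $\bar q_x=(q^j_x,q_x^{>j})$, in which $\w^j(x)=\{q_x^{>j}=0\}$.

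Take a point $x$ in the unbounded component given by Lemma \ref{cont}. Then $K\cap\w^{>p}(x)$ contains continua through $x$ of arbitrarily large diameter. If they all lie in $\w^j(x)$, we have a half-leaf. Otherwise $j<c$, and one of them, $\Gamma$, has a point $y_0$ with $q_x^{>j}(y_0)\ne0$.

By Lemma \ref{nondeg} and compactness, there are $C_1,C_2$ with the following property. For any $x'$ and any $y\in\w^{>p}(x')$ with $|\bar q_{x'}(y)|$ small,
\begin{equation}\label{sh}
\max_{|t|\le C_1}|q^j_{\phi_tx'}(\phi_ty)|\ge\frac{|\bar q_{x'}(y)|}{C_1},\qquad
\max_{|t|\le C_1}|\bar q_{\phi_tx'}(\phi_ty)|\le C_2|\bar q_{x'}(y)|.
\end{equation}
The maps $F^{-1}$ are triangular with diagonal linear part. So, as long as $|q^{>j}|$ is small, they multiply $|q^{>j}|$ by at most $e^{2\e-\chi_{j+1}}$, and they send
$$q^j\mapsto\alpha q^j+O(|q^{>j}|^2),\qquad\alpha\ge e^{-\chi_j-\e}.$$

Let $\bar\chi=(\chi_j+\chi_{j+1})/2$. For large $n$ we have $|q_{f^nx}^{>j}(f^ny_0)|>e^{n\bar\chi}$. So $f^n\Gamma$ contains a continuum through $f^nx$ on which $\max|\bar q_{f^nx}|=e^{n\bar\chi}$. We move it by a suitable $\phi_t$, which preserves $f^nK$. By \eqref{sh} we get a continuum $\Gamma_n\subset f^nK$ through a point $x_n$, with
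$$|\bar q_{x_n}|\le C_2e^{n\bar\chi}\ \text{ on }\Gamma_n,\qquad
|q^j_{x_n}(y_n)|\ge e^{n\bar\chi}/C_1\ \text{ for some }y_n\in\Gamma_n.$$

Now we apply $f^{-1}$ to $\Gamma_n$ a total of $n$ times. Throughout, the slower coordinates satisfy
$$|q^{>j}|\le C_2e^{n(\bar\chi-\chi_{j+1}+2\e)}\to0.$$
Along the orbit of $y_n$, induction shows that $|q^{>j}|\le C_1C_2|q^j|$ persists and that $|q^j|$ grows by a factor of at least $e^{-\chi_j-2\e}$ at each step. So at the end
$$|q^j|\ge e^{n(\bar\chi-\chi_j-2\e)}/C_1\to\infty.$$
Thus the continua $f^{-n}\Gamma_n\subset K$ pass through $f^{-n}x_n$, have $q^{>j}\to0$ uniformly, and have $\max|q^j|\to\infty$. Along a subsequence they accumulate on every point of a half-leaf of $\w^j$.
\end{proof}

\noindent{\bf Completion of the proof.}
Let $K_0$ be the closure of a leaf of $\w^{ss}$. We show by induction on $p$ that $K_0$ contains a set $\G^p_E(x)$ for some admissible $(p,E)$. For $p=0$ we take $E=E^0$. Suppose that the statement holds for some $p<c$, and let $K\subset K_0$ be the closure of that orbit.

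If $\Phi\equiv0$, then for every $x$
$$\G^p_E(x)\subset\w^{\le j}(x)\cap(x+E+E^{>j})=\G^j_E(x).$$
Both sides are graphs over $E$, so they coincide. The statement then holds for $(j,E)$.

If $\Phi\not\equiv0$, then $K\supset\w^j(x)$ for some $x$ by Lemma \ref{shear}. The pair $(j,E\oplus E^j)$ is admissible, since its orbits contain those of $(p,E)$. Let $y=x+v\in\G^j_{E\oplus E^j}(x)$, and let $t$ be the $E$-component of $v$. Then
$$\phi_{-t}y\in\w^{\le j}(x)\cap(x+E^{>p})=\w^j(x)\subset K.$$
Hence $\G^j_{E\oplus E^j}(x)\subset K$, which completes the inductive step.

For $p=c$ we have $\G^c_E(x)=x+E$. This set is dense by irreducibility, and so $K_0=\T^d$. \qed

\begin{thebibliography}{AGW}
\bibitem[A]{A} J. Auslander. \emph{Minimal flows and their extensions.} North-Holland, 1988.
\bibitem[AGW]{AGW} J. Auslander, E. Glasner, B. Weiss. On recurrence in zero dimensional flows. Forum Math. 19 (2007).
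\bibitem[ACW]{ACW} A. Avila, S. Crovisier, A. Wilkinson. Minimality of strong foliations of Anosov and partially hyperbolic diffeomorphisms. arXiv:2504.01085.
\bibitem[BDU]{BDU} C. Bonatti, L. D\'iaz, R. Ures. Minimality of strong stable and unstable foliations for partially hyperbolic diffeomorphisms. J. Inst. Math. Jussieu 1 (2002).
\bibitem[B]{B} A. Borel. \emph{Linear algebraic groups.} Second edition, Springer, 1991.
\bibitem[BH]{BH} A. Borel, Harish-Chandra. Arithmetic subgroups of algebraic groups. Ann. of Math. 75 (1962).
\bibitem[G08]{G08} A. Gogolev. Smooth conjugacy of Anosov diffeomorphisms on higher dimensional tori. J. Mod. Dyn. 2 (2008).
\bibitem[GKS]{GKS} A. Gogolev, B. Kalinin, V. Sadovskaya. Local rigidity for Anosov automorphisms. Math. Res. Lett. 18 (2011).
\bibitem[GMK]{GMK} A. Gogolev, I. Maimon, A. Kolmogorov. A numerical study of Gibbs $u$-measures for partially hyperbolic diffeomorphisms on $\T^3$. Exp. Math. 28 (2019).
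\bibitem[GSh]{GSh} A. Gogolev, Y. Shi. Joint integrability and spectral rigidity for Anosov diffeomorphisms. Proc. London Math. Soc. 127 (2023).
\bibitem[GK]{GK} M. Guysinsky, A. Katok. Normal forms and invariant geometric structures for dynamical systems with invariant contracting foliations. Math. Res. Lett. 5 (1998).
\bibitem[HW]{HW} W. Hurewicz, H. Wallman. \emph{Dimension theory.} Princeton University Press, 1941.
\bibitem[K24]{K24} B. Kalinin. Non-stationary normal forms for contracting extensions. In \emph{A vision for dynamics in the 21st century}, Cambridge University Press, 2024.
\bibitem[KS16]{KS16} B. Kalinin, V. Sadovskaya. Normal forms on contracting foliations: smoothness and homogeneous structure. Geom. Dedicata 183 (2016).
\bibitem[KS25]{KS25} B. Kalinin, V. Sadovskaya. Rigidity of strong and weak foliations. arXiv preprint, 2025.
\bibitem[M]{M} G. Margulis. Discrete subgroups and ergodic theory. In \emph{Number theory, trace formulas and discrete groups}, Academic Press, 1989.
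\bibitem[PS]{PS} E. Pujals, M. Sambarino. A sufficient condition for robustly minimal foliations. Ergodic Theory Dynam. Systems 26 (2006).
\bibitem[Z]{Z} R. Zimmer. \emph{Ergodic theory and semisimple groups.} Birkh\"auser, 1984.
\end{thebibliography}
\end{document}
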